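# Polynomial isogeny estimates and the isogeny conjecture for Anderson A-motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of the Masser–Wüstholz isogeny theorem for all semisimple Anderson A-motives over all finitely generated fields, in generic and special characteristic. It implies the isogeny conjecture in every transcendence degree. For Drinfeld modules of rank $r$ we lower the exponent $10(r+1)^7$ of David and Denis to $4r^3+\varepsilon$. We also obtain polynomial bounds for torsion on abelian $t$-modules in generic characteristic.

## 1. Introduction

### Previous results

Masser and Wüstholz [MW] bounded the least degree of an isogeny between abelian varieties over a number field by a power of the height. The analogue for Drinfeld $\mathbb F_q[t]$-modules is due to David and Denis [DD, Theorem 1.3]. If $\varphi,\varphi'$ have rank $r$, are defined over a finite extension $K$ of $F=\mathbb F_q(\theta)$, and are isogenous over $\bar K$, then some isogeny between them has degree at most
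$$c(q,r)\,\big([K:F]\,h(\varphi)\big)^{10(r+1)^7}.$$
Here $h(\varphi)$ is the maximum of $1$ and the Weil heights of the coefficients of $\varphi_t$. To my knowledge this is the best known bound, and none is known for general A-motives [An].

The *isogeny conjecture* is the qualitative statement: for a semisimple A-motive $M$ over a finitely generated field, only finitely many isomorphism classes of $M'$ admit a separable isogeny $M'\to M$. After Taguchi's work on Drinfeld modules [Tag], Pink [P] proved it in transcendence degree at most one. Stalder [S, §1] suggested that the general case should follow by combining [P] with his semisimplicity theorem. I know of no written proof, and neither result is used below.

### Definitions

Let $K$ be finitely generated over $\mathbb F_q$, of transcendence degree $\nu$. Let $\kappa$ be its constant field and $f=[\kappa:\mathbb F_q]$. Fix a normal projective model $X/\kappa$ of $K$. Degrees of divisors are taken over $\kappa$, relative to a fixed projective embedding if $\nu\ge2$.

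Put $L=K(t)$. Let $\sigma$ raise coefficients to the $q$-th power and fix $t$. For a matrix $U$ over $L$, let $\deg_tU$ be the largest pole order of its entries at $t=\infty$. For a prime divisor $v$ of $X$, extend $\operatorname{ord}_v$ to $L$ as the Gauss valuation, and put
$$\lambda_v(U)=-\min_{i,j}\operatorname{ord}_vU_{ij},\qquad h(U)=\sum_v\deg(v)\max(0,\lambda_v(U)).$$
Then $\lambda_v(UV)\le\lambda_v(U)+\lambda_v(V)$ and $\lambda_v(U^\sigma)=q\lambda_v(U)$, and likewise for $h$. If $K$ is finite over $F$, then $h$ is $[K:F]/f$ times the absolute Weil height.

Fix $\theta\in K$, an integer $d\ge1$ and a real number $H\ge2$. We say that $G\in \mathrm{GL}_n(L)$ has **size $(d,H)$** if the matrices $(t-\theta)^dG^{\pm1}$ are polynomial and
$$\deg_tG^{\pm1}\le d,\qquad h(G)+h(G^{-1})+d\,h(\theta)\le H.$$
Write $G_i=GG^\sigma\cdots G^{\sigma^{i-1}}$.

Let $A$ be the ring of functions regular outside one closed point of a smooth, projective, geometrically irreducible curve over $\mathbb F_q$. Fix an $\mathbb F_q$-algebra map $\iota:A\to K$. An *A-motive* is a finite projective $A\otimes K$-module $M$ with a $\sigma$-linear map $\tau$ whose linearization is injective, with cokernel killed by a power of the ideal $(a\otimes1-1\otimes\iota(a):a\in A)$.

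An *isogeny* is an injective morphism whose cokernel has finite $K$-dimension $\ell$. Its *degree* is $q^\ell$. It is *separable* if the linearization of $\tau$ is bijective on the cokernel. This is automatic in *generic characteristic*, that is, when $\iota$ is injective. *Semisimple* means semisimple in the isogeny category [S, §2].

Choose a nonconstant $t\in A$, put $\theta=\iota(t)$, and choose generators of the $\mathbb F_q[t]$-algebra $A$. A *presentation of rank $r$* of $M$ is a $K[t]$-basis $e_1,\dots,e_r$. In it, $\tau x=\Theta x^\sigma$ and the generators act by matrices $\rho_k$. The presentation has size $(d,H)$ if $\Theta$ does and all $\deg_t\rho_k\le d$. Every A-motive has a presentation of some size.

We call $M$ *pure* if $M\otimes_{K[t]} K((1/t))$ contains a $K[[1/t]]$-lattice $\Lambda$ such that $\tau^b\Lambda$ spans $t^a\Lambda$, for some integers $a$ and $b>0$. In that case
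$$\deg_t\Theta_i^{\pm1}\le\pm(a/b)\,i+O(1).\tag{1}$$

### New results

Throughout, $c$ denotes an effectively computable constant, which may change from line to line.

**Theorem A.** *Let $M$ be a semisimple A-motive over $K$ with a presentation of rank $r$ and size $(d,H)$. If $M'$ admits a separable isogeny $M'\to M$, then it admits one of degree at most*
$$c(q,r,d,\nu)\,(q^fH)^{5r^3(r+1)d}.$$
*If the characteristic is generic and $M$ is pure, the factor $q^f$ can be omitted.*

For pure motives over finite extensions of $F$, the bound is therefore polynomial in both the field degree and the Weil height.

**Corollary B.** *The isogeny conjecture holds over every finitely generated field.*

**Theorem C.** *In the situation of David and Denis, for every $\varepsilon>0$ there is an isogeny $\varphi\to\varphi'$ of degree at most $c(q,r,\varepsilon)\big([K:F]\,h(\varphi)\big)^{4r^3+\varepsilon}$.*

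**Theorem D.** *Let $\mathbb E$ be an abelian $t$-module over $K$ in generic characteristic, whose motive has a presentation of rank $r$ and size $(d,H)$. If $x\in\mathbb E(K)$ has annihilator $(a)\ne0$ in $\mathbb F_q[t]$, then*
$$q^{\deg a}\le c(q,r,d,\nu)\,H^{9(r+1)d}.$$

Over global fields, an extension of degree $D$ multiplies $H$ by at most $D$. So Theorem D gives polynomial lower bounds for Galois orbits of torsion points. For a fixed Drinfeld module, sharper bounds are due to Breuer [B].

All of these results follow from one estimate.

**Theorem E.** *Let $G\in\mathrm{GL}_n(L)$ have size $(d,H)$, and put $\tau u=Gu^\sigma$. Let $R$ be a matrix over $K[t]$ with $\deg_tR\le d$ whose kernel in $L^n$ is $\tau$-stable. Then for every $\varepsilon>0$ the $\mathbb F_q[t]$-module*
$$S=\{u\in K[t]^n:\ \tau u=u,\ Ru=0\}$$
*has a basis of vectors of $t$-degree at most*
$$(4nd+\varepsilon)\log_qH+2ndf+c(q,n,d,\nu,\varepsilon).$$
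*The term $2ndf$ can be omitted if $\theta$ is transcendental over $\mathbb F_q$ and $\sup_i\deg_tG_i<\infty$.*

### The method

Hartl and Hüsken construct a global model by intersecting a generic module with a formal one [HH, Theorem 5.3]. They then use the Frobenius equation of the comparison matrix, and its determinant, to show that the intersection loses nothing [HH, Corollary 5.5].

We use their determinant argument in Lemma 6.1(a). Our proof also involves a similar intersection, with completion along the diagonal of $X\times X$ rather than at the characteristic place. The intersection is then the constant part of the Frobenius module (§3). The main new point is that membership in it can be tested by linear equations of $t$-degree $O(\log H)$ (§4).

Other borrowed ideas are the Taylor expansion of Frobenius modules [Ma], zero estimates from Mahler's method [N], Harder–Narasimhan gaps [P], and the final bootstrapping of heights [MW].

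## 2. Heights of subspaces

Let $k$ be a field and $V_0$ a finite-dimensional $k$-space. A $k(t)$-subspace $V\subset V_0(t):=V_0\otimes_k k(t)$ extends to a subbundle $\mathcal V\cong\bigoplus\mathcal O(-b_i)$ of $V_0\otimes\mathcal O_{\mathbb P^1}$, with $b_i\ge0$. Put $\operatorname{ht}V=\sum b_i$.

**Lemma 2.1.**

(a) *The module $V\cap V_0[t]$ has a basis of degrees $b_i$, called a reduced basis. Its exterior product has degree $\operatorname{ht}V$ and no zero on the affine line. If $V$ is spanned by polynomial vectors of degree $\le m$, then all $b_i\le m$.*

(b) *The height is unchanged by extending $k$ or enlarging $V_0$. The annihilator $V^\perp$ has the same height as $V$.*

(c) *Suppose a $k(t)$-linear map $\phi:V\to V_1(t)$ preserves polynomial vectors and raises their degrees by at most $m$. Then $\operatorname{ht}\ker\phi\le\operatorname{ht}V+m\operatorname{rank}\phi$.*

*Proof.* Part (a) restates the splitting of $\mathcal V$. For (b), the splitting commutes with base change, and $V^\perp$ corresponds to the dual of $(V_0\otimes\mathcal O)/\mathcal V$. In (c), $\phi$ extends to a map $\mathcal V\to V_1\otimes\mathcal O(m)$, whose image has degree at most $m\operatorname{rank}\phi$. ∎

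## 3. The constant part as an intersection

In §§3–5, $G$ and $\tau$ are as in Theorem E. Let $C$ be the sum of all finite-dimensional $\tau$-stable $\kappa(t)$-subspaces of $L^n$. Put
$$W=LC,\qquad Z=\sum_v\max(0,\lambda_v(G^{-1}))\,v,\qquad E_j=H^0(X,\mathcal O(jZ)).$$
Note that $\deg Z\le H$. If $\nu=0$, then $E_1=\kappa$ and $C=\kappa(t)^n$ has height zero. So in §§3–4 we assume $\nu\ge1$.

### Expansion along the diagonal

The variety $X_L=X\times_\kappa L$ is integral and normal. The generic point of $X$ defines a smooth $L$-point of it. Let $x_1,\dots,x_\nu$ be a separating transcendence basis of $K/\kappa$. The completed local ring at this point is $L[[z_1,\dots,z_\nu]]$, where $z_i=x_i\otimes1-1\otimes x_i$. Thus the function field $\mathcal F$ of $X_L$ embeds in $\operatorname{Frac}L[[z]]$.

For $a\in K$, let $T(a)\in K[[z]]$ be the expansion of $a\otimes1$. Its constant term is $a$. Extend $T$ to a homomorphism $L\to L[[z]]$ by $T(t)=t$. The map $K\otimes_\kappa L\to L[[z]]$, $a\otimes b\mapsto T(a)b$, is injective.

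Extend $\sigma$ to $L[[z]]$ by $z_i\mapsto z_i^q$. On $K[[z]]$ it is the $q$-th power map, so it commutes with $T$ and preserves $\mathcal F$.

Write $\operatorname{ord}$ for the $z$-adic order, taking the minimum over the entries of a matrix. For a matrix $\Psi$ over $\mathcal F$, let $\operatorname{pol}\Psi$ be the degree of the least common polar divisor of its entries on $X_L$. This is subadditive under sums and products. We use three facts.

* **(F1)** If $\Psi\ne0$, then $\operatorname{ord}\Psi\le\operatorname{pol}\Psi$. Indeed, the multiplicity of an effective divisor at a smooth rational point is at most its degree.
* **(F2)** $\operatorname{pol}\Psi^\sigma\le q\operatorname{pol}\Psi$. Indeed, $\sigma$ is a base change composed with the relative Frobenius, and pullback by the latter multiplies degrees of divisors by $q$.
* **(F3)** If $b\neq0$ and the entries of $\Psi$ are sections of $\mathcal O(Z')$, then $\operatorname{pol}(\Psi/b)\le\deg Z'$.

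The coefficients of $(t-\theta)^dG$ and of $(t-\theta)^d$ are sections of one divisor of degree $h(G)+d\,h(\theta)$. So (F3) gives $\operatorname{pol}T(G)\le H$.

Since $T(G)G^{-1}\equiv1 \bmod (z)$, the identity
$$T(G_{N+1})G_{N+1}^{-1}=T(G_N)\,\big(T(G)G^{-1}\big)^{\sigma^N}G_N^{-1}$$
shows that there is $Y\in\mathrm{GL}_n(L[[z]])$ with
$$Y\equiv T(G_N)G_N^{-1}\pmod{(z)^{q^N}}\quad\text{for all }N.\tag{2}$$
Passing to the limit gives $T(G)Y^\sigma=YG$. Thus the operator $\hat\tau\psi=T(G)\psi^\sigma$ satisfies
$$\hat\tau(Yw)=Y\tau w\quad(w\in L^n),\qquad\operatorname{ord}\hat\tau\psi=q\operatorname{ord}\psi.\tag{3}$$

**Lemma 3.1.** *We have $C\subset E_1^n\otimes_\kappa\kappa(t)$. If the columns of $U$ form a $\kappa(t)$-basis of $C$, then:*

(a) *$T(U)=YU$;*

(b) *the columns of $U$ form an $L$-basis of $W$;*

(c) *their exterior product has no zero at any $t=\alpha\in\bar K\setminus\bar{\mathbb F}_q$.*

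*Proof.* First let $U$ be a basis matrix of any nonzero finite-dimensional $\tau$-stable $\kappa(t)$-subspace. Since $\sigma$ is bijective on $\kappa(t)$, we have
$$GU^\sigma=U\Gamma\tag{4}$$
with $\Gamma$ invertible over $\kappa(t)$.

Let $\alpha\in\bar K\setminus\bar{\mathbb F}_q$. For $i\in\mathbb Z$, let $o_i$ be the least order of an entry of $U$ at $t=\alpha^{q^i}$. These points are distinct, so $o_i=0$ for $|i|$ large. By (4), $o_i=o_{i-1}$ unless $\alpha^{q^i}=\theta$, which happens at most once. Hence all $o_i$ vanish.

It follows that $aU$ is polynomial for some nonzero $a\in\mathbb F_q[t]$. Equation (4) also gives $q\lambda_v(U)\le\lambda_v(G^{-1})+\lambda_v(U)$. So the coefficients of $aU$ lie in $E_1$. This proves the inclusion. In particular $C$ is finite-dimensional, and we now let $U$ be a basis of $C$.

We have $U=G_NU^{\sigma^N}\Gamma_N^{-1}$ and $T(\Gamma_N)=\Gamma_N$. Also $T(U^{\sigma^N})\equiv U^{\sigma^N}$ modulo $(z)^{q^N}$. Together with (2), this gives (a).

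The columns of $T(U)$ are $L$-independent, because $E_1\otimes_\kappa L$ embeds in $L[[z]]$. So (a) gives (b). For (c), apply the argument with the orders $o_i$ to the exterior product of the columns in (4). ∎

**Lemma 3.2 (intersection).** $W=\{w\in L^n:Yw\in\mathcal F^n\}$.

*Proof.* Call the right side $W'$. It contains $W$ by Lemma 3.1 and is $\tau$-stable by (3). Let $P$ be a basis matrix of $W'$, with $s'$ columns, and put $\Psi=YP$. Then $\Psi$ is a matrix over $\mathcal F$ of rank $s'$, and $T(G)\Psi^\sigma=\Psi\Gamma$ for some $\Gamma$ over $L$.

Choose a finitely generated $\kappa$-algebra $O\subset K$ such that the entries of $\Psi$ are fractions from $(K\otimes_\kappa O)[t]$ and those of $\Gamma$ are fractions from $O[t]$. Choose a maximal ideal of $O$ modulo which the denominators and one nonzero maximal minor of $\Psi$ remain nonzero. Its residue field $\kappa'$ is finite, and $K'=K\otimes_\kappa\kappa'$ is a field.

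Reduction commutes with $q$-th powers. We obtain $\bar\Psi$ over $K'(t)$, of rank $s'$, with $G\bar\Psi^\sigma=\bar\Psi\bar\Gamma$ and $\bar\Gamma$ over $\kappa'(t)$.

Write $\bar\Psi=\sum\beta_j\Psi_j$, where $(\beta_j)$ is a $\kappa$-basis of $\kappa'$ and the $\Psi_j$ are matrices over $L$. The $\beta_j^q$ also form a basis. Comparing coefficients in it shows that the $\kappa(t)$-span of the columns of all the $\Psi_j$ is $\tau$-stable. These columns therefore lie in $C$, and $\dim W\ge s'$. ∎

**Lemma 3.3 (zero estimate).** *Let $w\in L^n$ and $\psi\in\mathcal F^n$, and let $B\ge\max(H,\operatorname{pol}\psi)$. If $\operatorname{ord}(Yw-\psi)>4q^nB$, then $Yw=\psi$.*

*Proof.* The $L$-span of all $\tau^iw$ is spanned by $w,\dots,\tau^{n-1}w$. Since $\tau$ preserves linear independence, it is also spanned by $\tau w,\dots,\tau^nw$. Write $w=\sum_{i=1}^na_i\tau^iw$ with $a_i\in L$.

Suppose $\xi=Yw-\psi\ne0$. By (3),
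$$\xi-\sum_{i=1}^n a_i\hat\tau^i\xi=-\psi+\sum_{i=1}^n a_i\hat\tau^i\psi .$$
Since $\operatorname{ord}\xi>0$, the left side has order exactly $\operatorname{ord}\xi$. By (F2) and induction,
$$\operatorname{pol}\hat\tau^i\psi\le q^iB+H\frac{q^i-1}{q-1}\le2q^iB.$$
So the right side has $\operatorname{pol}\le4q^nB$. This contradicts (F1). ∎

## 4. The constant part has logarithmic height

By (F1), $E_j\otimes_\kappa K$ embeds into the space of power series truncated after degree $jH$. Hence $\dim E_j\le(jH+1)^\nu$.

Fix the least $j\ge0$ with
$$\dim E_{j+1}\le2\dim E_j.\tag{5}$$
Then $2^j\le\dim E_j\le(jH+1)^\nu$, so $j\le c\log H$. Put $B=n(j+1)H$, and let $N$ be the least integer with $q^N>5q^nB$. For every $\varepsilon>0$,
$$N\le(1+\varepsilon)\log_qH+c(q,n,\nu,\varepsilon).\tag{6}$$

**Proposition 4.1.** *As a subspace of $E_1^n\otimes_\kappa\kappa(t)$, the space $C$ has height at most $4ndN$.*

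*Proof.* Let $s=\dim W$, which we may assume positive. Let $J$ be the finite-dimensional $K$-algebra $K[[z]]/(z)^{q^N}$. Put
$$\delta=\prod_{i<N}(t-\theta^{q^i})^d,\qquad\Delta=T(\delta),\qquad\Phi=T(\delta G_N).$$
Regard $\Delta$ and $\Phi$ as polynomials in $t$ over $J$. Then $\Delta$ is monic of degree $dN$ and is a unit of $J(t)=J\otimes_KL$. Also $\deg_t\Phi\le2dN$. By (2),
$$\Delta\,Y\,G_N=\Phi\quad\text{over }J(t).\tag{7}$$

*Step 1: equations of low degree.* Let $V_i\subset J(t)$ be the $L$-span of $\Delta\,T(E_i)$. By Lemma 2.1(a), $\operatorname{ht}V_i\le dN\dim E_i$.

Let $V_i^+\supset V_i$ be the common kernel of the linear forms in $J^\vee[t]$ that vanish on $V_i$ and have degree at most $2dN$. In a reduced basis of $V_i^\perp$, at most $\operatorname{ht}V_i/(2dN+1)$ vectors have larger degree. So (5) gives
$$\dim V_{j+1}^+/V_{j+1}<\dim E_j.\tag{8}$$

Multiplication by an element of $T(E_j)$ maps $V_1$ into $V_{j+1}$. It does not involve $t$, so composing a linear form with it does not raise the degree of the form. Therefore
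$$T(E_j)\,V_1^+\subset V_{j+1}^+.\tag{9}$$

*Step 2: these equations suffice.* We claim that
$$W=\{w\in L^n:\Delta Yw\in(V_1^+)^n\}.\tag{10}$$
The inclusion $\subset$ follows from Lemma 3.1.

Conversely, let $w$ belong to the right side, and let $g$ be a coordinate of $Yw$. By (9), $b\mapsto\Delta gb$ defines an $L$-linear map
$$E_j\otimes_\kappa L\longrightarrow V_{j+1}^+/V_{j+1}.$$
By (8) its kernel is nonzero. Hence there are $0\ne b\in E_j\otimes L$ and $b'\in E_{j+1}\otimes L$ with $\operatorname{ord}(gb-b')\ge q^N$. By (F1) and (F3),
$$\operatorname{ord}(g-b'/b)\ge q^N-jH>4q^nB,\qquad\operatorname{pol}(b'/b)\le(j+1)H.$$
Doing this for every coordinate gives $\psi\in\mathcal F^n$ with $\operatorname{pol}\psi\le B$ and $\operatorname{ord}(Yw-\psi)>4q^nB$. Lemmas 3.3 and 3.2 give $w\in W$. This proves (10).

By (7) and (10), $G_N^{-1}W=\{y:\Phi y\in(V_1^+)^n\}$. This space is cut out by polynomial linear forms of degree at most $4dN$. It is also the $L$-span of $\sigma^N(W)$, because $\tau^NW$ spans $W$. Thus it is the base change of $W$ along $\sigma^N:K\to K$. Lemma 2.1(b),(c) now give
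$$\operatorname{ht}W\le4(n-s)dN.\tag{11}$$

*Step 3: comparison of determinants.* Let $U$ and $P$ be reduced bases of $C$ and $W$. Then $U=P\Gamma$ for a square matrix $\Gamma$ over $K[t]$. View $Y$ as an $L$-linear map $L^n\to J(t)^n$, and take exterior powers over $L$. Lemma 3.1(a) gives
$$\textstyle\bigwedge^sT(U)=\det\Gamma\cdot\bigwedge^s(YP).\tag{12}$$

Since $q^N>H$, the space $E_1\otimes_\kappa K$ embeds in $J$. So the left side of (12) is a polynomial vector of degree $\operatorname{ht}C$ with no zero on the affine line. From $Y=\Delta^{-1}\Phi G_N^{-1}$ we get $\deg_tY\le2dN$. Therefore
$$\operatorname{ht}C\le\deg\det\Gamma+2sdN+\operatorname{ht}W.$$

By Lemma 3.1(c), all roots of $\det\Gamma$ lie in $\bar{\mathbb F}_q$. By (12), the multiplicity of a root is at most $s$ times the pole order of $Y$ there. There are two cases.

* If $\theta$ is transcendental, $Y$ has no pole in $\bar{\mathbb F}_q$. Indeed $\Delta-\delta$ is nilpotent, so the poles of $Y$ are roots of $\delta$.
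* If $\theta\in\kappa$, then $\Delta=\delta$ and $\delta^2Y$ is polynomial.

In both cases $\deg\det\Gamma\le2sdN$. Together with (11), this gives $\operatorname{ht}C\le4ndN$. ∎

## 5. Proof of Theorem E

Put $\eta=1$ if $\theta$ is transcendental. Otherwise put $\eta=\prod_{i<f}(t-\theta^{q^i})^d\in\mathbb F_q[t]$. We claim that the following holds with $\omega=2df$.

> $(*)$ For $0\le i\le f$, the map $\eta\tau^i$ preserves $C\cap K[t]^n$ and raises degrees by at most $\omega$.

For algebraic $\theta$ this is clear, since $\eta G_i$ is polynomial of degree at most $2df$. For transcendental $\theta$, the poles of $G_i$ on the affine line are transcendental, and elements of $C$ have no such poles by Lemma 3.1.

Under the extra hypothesis of Theorem E, $(*)$ holds with $\omega=nd$. To see this, let $O_\infty\subset L$ be the local ring at $t=\infty$, and let $e$ be a standard basis vector. The module $\Lambda=\sum_iO_\infty\tau^ie$ is bounded, hence free of rank at most $n$. The $K$-space $\Lambda/t^{-1}\Lambda$ is spanned by the iterates of $e$ under a semilinear map, hence by the first $n$ of them. By Nakayama's lemma these generate $\Lambda$. So $\deg_tG_i\le(n-1)d$ for all $i$.

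Now put
$$C'=\{u\in C:\tau^fu=u,\ Ru=0\}.$$
This space is $\tau$-stable and contains $S$. We may assume $C'\ne0$. It is the kernel of the $\kappa(t)$-linear map $u\mapsto(\eta(\tau^fu-u),Ru)$ on $C$. By $(*)$ and Lemma 2.1, it has a basis of polynomial vectors $w_k$ of degree at most $\operatorname{ht}C+(n-1)\omega$.

The $\tau$-fixed part of $C'$ is $\mathbb F_q(t)S$. The $\mathbb F_q(t)$-linear map $\operatorname{Tr}=\sum_{i<f}\tau^i$ sends $C'$ onto it, because $\operatorname{Tr}(\alpha u)=\operatorname{Tr}_{\kappa/\mathbb F_q}(\alpha)u$ for $\alpha\in\kappa$ and fixed $u$. Hence the vectors $\eta\operatorname{Tr}(\alpha w_k)$, with $\alpha\in\kappa$, span $\mathbb F_q(t)S$. They lie in $S$ and have degree at most $\operatorname{ht}C+n\omega$.

Finally, $S$ is the set of all polynomial vectors in $\mathbb F_q(t)S$. By Lemma 2.1(a) over $\mathbb F_q$, it has a basis with the same degree bound. Proposition 4.1 and (6) finish the proof. ∎

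## 6. Presentations of isogenous motives

Let $M$ have a presentation of rank $r$ and size $(d,H)$. Put $\mu_v=\max(0,\lambda_v(\Theta))$. A *point* of $M$ is a $K$-linear map $\chi:M\to\bar K$ with $\chi(\tau m)=\chi(m)^q$.

We use the following standard form of Lang's theorem. The points that kill a $\tau$-stable submodule of finite codimension form a finite set. If the linearization of $\tau$ is bijective on the quotient, these points span its $\bar K$-dual.

**Lemma 6.1.** *Let $M'\subset M$ be an isogeny of degree $q^\ell$.*

(a) *The determinant of a basis matrix $P$ of $M'$ is a $K^\times$-multiple of a monic $a\in\mathbb F_q[t]$ of degree $\ell$. In particular $aM\subset M'$.*

(b) *If a point $\chi$ kills $bM$ for some nonzero $b\in\mathbb F_q[t]$, then $-\operatorname{ord}_v\chi(t^ie_j)\le\mu_v$ for all $i,j$ and every extension of $v$ to $\bar K$.*

*Proof.* (a) This is the determinant argument of [HH]. We have $\Theta P^\sigma=P\Theta'$, where $\Theta'$ is the matrix of $\tau$ on $M'$. Both $\det\Theta$ and $\det\Theta'$ are constants times powers of $t-\theta$. Comparing degrees shows that the powers agree. So the monic associate of $\det P$ is fixed by $\sigma$.

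(b) The elements $\chi(t^ie_j)$ take only finitely many values, since $(\mathbb F_q[t]/b)^r$ is finite. Assume $\chi\neq 0$, and let $m$ be the maximum of their pole orders. The equations $\chi(t^ie_j)^q=\chi(t^i\Theta e_j)$ give $qm\le\mu_v+m$. ∎

**Proposition 6.2.** *Let $M$ be semisimple and let $M'\subset M$ be a separable isogeny of degree $q^\ell$. Then $M'$ has a presentation of size $\big(rd,\ c(q,r)(\ell+1)H\big)$.*

*Proof. Step 1: a basis of small height.* Order the monomials $t^ie_j$ lexicographically by $(i,j)$. Let $b_j$ be least such that $t^{b_j}e_j$ is the leading monomial of an element of $M'$. The *standard* monomials $t^ie_j$ with $i<b_j$ form a basis $m_1,\dots,m_\ell$ of $M/M'$.

By the division algorithm, $M'$ has a basis
$$p_j=t^{b_j}e_j-(\text{a $K$-combination of smaller standard monomials}).$$
Let $P$ be its matrix. Then $P\operatorname{diag}(t^{-b_j})$ is regular and invertible at $\infty$, and $\det P$ is monic. By Lemma 6.1(a), $\det P\in\mathbb F_q[t]$.

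Choose points $\chi_1,\dots,\chi_\ell$ killing $M'$ such that $\Xi=(\chi_i(m_k))$ is invertible. Let $\Omega\in\mathrm{GL}_\ell(K)$ be the matrix of $\tau$ on $M/M'$. Then $\Xi^\sigma=\Xi\Omega$, so $(\det\Xi)^{q-1}\in K^\times$.

Apply Cramer's rule to the equations $\chi_i(p_j)=0$. Lemma 6.1(b) gives
$$0\le\lambda_v(P)\le\ell\mu_v+\operatorname{ord}_v\det\Xi.$$
Principal divisors have degree zero, so $h(P)\le\ell H$. The adjugate formula gives $h(P^{-1})\le(r-1)\ell H$.

Put $\tilde\Theta=P^{-1}\Theta P^\sigma$ and $\tilde\rho_k=P^{-1}\rho_kP$. These matrices are polynomial, and $h(\tilde\Theta^{\pm1})\le c(\ell+1)H$. The $(i,j)$ entries of $\tilde\Theta^{\pm1}$ and of $\tilde\rho_k$ have $t$-degree at most $d+b_j-b_i$.

*Step 2: splitting at the large gaps.* Reorder the $p_j$ so that $b_1\le\dots\le b_r$. Cut the indices into blocks wherever $b_{j+1}-b_j>d$. A polynomial of negative degree is zero, so $\tilde\Theta$ and the $\tilde\rho_k$ are block upper triangular. Their diagonal blocks, and those of $\tilde\Theta^{-1}$, have degree at most $rd$.

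The blocks define a flag of A-submotives of $M'$. Since $M'$ is semisimple, this flag is split by orthogonal idempotents $\pi_i\in\operatorname{End}(M')\otimes_{\mathbb F_q[t]}\mathbb F_q(t)$. Their matrices in the basis $(p_j)$ satisfy $\pi_i^\sigma=\tilde\Theta^{-1}\pi_i\tilde\Theta$. Hence
$$\lambda_v(\pi_i)\le\lambda_v(\tilde\Theta)+\lambda_v(\tilde\Theta^{-1}).$$

Let $\Pi$ be the matrix whose $j$-th column is the $j$-th column of $\pi_i$, where $j$ lies in block $i$. Then $\Pi$ is block upper triangular with identity diagonal blocks, and $h(\Pi)\le c(\ell+1)H$. The matrices $\Pi^{-1}\tilde\Theta\,\Pi^\sigma$ and $\Pi^{-1}\tilde\rho_k\Pi$ are the block diagonal parts of $\tilde\Theta$ and $\tilde\rho_k$.

*Step 3: returning to an integral basis.* The entries of $\Pi$ have denominators in $\mathbb F_q[t]$. On the ring of such functions, taking the polynomial part does not increase any $\lambda_v$.

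Factor $\Pi=\Pi'\Pi''$ into upper unitriangular matrices, with $\Pi'$ polynomial and $\Pi''-1$ vanishing at $\infty$. To do so, induct on $j-i$ and take polynomial and fractional parts in
$$\Pi'_{ij}+\Pi''_{ij}=\Pi_{ij}-\sum_{i<k<j}\Pi'_{ik}\Pi''_{kj}.$$
The same induction bounds $\lambda_v$ of both $(i,j)$ entries by $(j-i)\lambda_v(\Pi)$. So $h(\Pi'^{\pm1})\le c(\ell+1)H$.

In the basis $P\Pi'$ of $M'$, the matrix of $\tau$ is
$$\Theta'=\Pi'^{-1}\tilde\Theta\,\Pi'^{\sigma}=\Pi''\big(\Pi^{-1}\tilde\Theta\,\Pi^\sigma\big)(\Pi''^{\sigma})^{-1}.$$
The first expression gives $h(\Theta'^{\pm1})\le c(\ell+1)H$. The second gives $\deg_t\Theta'^{\pm1}\le rd$. The same argument bounds the degrees of the new matrices $\rho_k'$ by $rd$.

Finally, separability and the snake lemma identify the cokernels of the linearizations of $\tau$ on $M'$ and on $M$. Hence $(t-\theta)^d\Theta'^{-1}$ is polynomial. ∎

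## 7. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* Choose a separable isogeny $M'\to M$ of least degree $q^\ell$. Give $M'$ the presentation $(\Theta',\rho'_k)$ of Proposition 6.2. Then
$$\operatorname{Hom}(M',M)=\{U\in K[t]^{r\times r}:\ U=\Theta U^\sigma\Theta'^{-1},\ \rho_kU=U\rho_k'\text{ for all }k\}.$$

This is a module $S$ as in Theorem E. Here $n=r^2$, and $G=\Theta\otimes(\Theta'^{-1})^{\mathsf T}$ has size $\big((r+1)d,\ c(\ell+1)H\big)$. The equations $\rho_kU=U\rho'_k$ define a $\tau$-stable subspace, because the action of $A$ commutes with $\tau$. Let $U_1,\dots,U_s$ be the basis given by Theorem E.

A combination $U=\sum a_kU_k$ with $a_k\in\mathbb F_q[t]$ is a separable isogeny exactly when $\det U\ne0$ and the $r\times2r$ matrix $\big(U(\theta)\mid\Theta(\theta)\big)$ has rank $r$. Our chosen isogeny satisfies both conditions. Let $a_k^0$ be its coordinates, and fix an $r\times r$ minor of that matrix which is nonzero for it. We must keep two nonzero polynomials of degree at most $r$ from vanishing: the determinant, in the $a_k$, and the minor, in the $a_k(\theta)$.

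Let $m$ be least with $q^m>2r$, and let $\mathcal A\subset\mathbb F_q[t]$ be the set of polynomials of degree $<m$. By the Schwartz–Zippel lemma, a nonzero polynomial of degree at most $r$ vanishes on less than half of any grid with sides of cardinality $q^m$.

* If evaluation at $\theta$ is injective on $\mathcal A$, both conditions can be met with $a_k\in\mathcal A$.
* Otherwise the minimal polynomial $p$ of $\theta$ has degree $<m$. Take $a_k\in(a_k^0\bmod p)+p\mathcal A$. This preserves the minor, and some such choice has $\det U\ne0$.

In both cases $\deg a_k<2m$.

By minimality, $\ell\le\deg\det U\le r\deg_tU$. Put $\gamma=r^3(r+1)d$. Theorem E, with $\varepsilon$ small enough, yields
$$\ell\le\tfrac92\gamma\log_q\big((\ell+1)H\big)+2\gamma f+c.$$
Since $\tfrac92\gamma\log_q(\ell+1)\le\ell/10+c$, we obtain $\ell\le5\gamma(\log_qH+f)+c$.

Suppose that $M$ is pure. We have $\Theta'_i=(P\Pi')^{-1}\Theta_i(P\Pi')^{\sigma^i}$, so (1) shows that $\deg_tG_i$ is bounded above. In generic characteristic $\theta$ is transcendental, and the term involving $f$ can be omitted. ∎

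*Proof of Corollary B.* By Theorem A and Lemma 6.1(a), there is one nonzero $a\in\mathbb F_q[t]$ such that every $M'$ in question has a separable embedding with $aM\subset M'\subset M$. Such an $M'$ is the common kernel of the points that kill it. These belong to the finite set of points that kill $aM$. So there are finitely many $M'$. ∎

## 8. Drinfeld modules and torsion

*Proof of Theorem C.* All modules of rank one are isomorphic over $\bar K$, so let $r\ge2$. Let $q^\ell$ be the least degree of an isogeny $\varphi\to\varphi'$. Put $D=[K:F]$ and $h_0=h(\varphi)$.

For $\varphi_t=\theta+g_1\tau+\dots+g_r\tau^r$, the graded height is
$$h_{\rm gr}(\varphi)=\frac1{[K:F]}\sum_vn_v\log_q\max_i|g_i|_v^{1/(q^i-1)},$$
where the $n_v$ are the local degrees. It is invariant under $\bar K$-isomorphism and is at most $rh_0$. Breuer, Pazuki and Razafinjatovo [BPR, Theorem 3.1] proved that an isogeny of degree $q^\ell$ changes it by at most $\ell+\frac q{q-1}-\frac{q^r}{q^r-1}$. Hence $h_{\rm gr}(\varphi')\le rh_0+\ell+1$.

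After an extension of $K$ of degree bounded in terms of $q$ and $r$, we may replace both modules by isomorphic ones with $g_r=1$. Their coefficients then have Weil height at most $c(\ell+1)h_0$.

After a further extension of degree at most $r(q^r-1)$, all homomorphisms $\varphi\to\varphi'$ are defined over $K$. Indeed, they are defined over $K^{\rm sep}$, and $\operatorname{End}^0(\varphi)=\operatorname{End}(\varphi)\otimes\mathbb F_q(t)$ is a field of degree at most $r$ over $\mathbb F_q(t)$. The Galois group acts on this field through a group of order at most $r$. The kernel acts on the $\operatorname{End}^0(\varphi)$-line $\operatorname{Hom}(\varphi,\varphi')\otimes\mathbb F_q(t)$ by roots of unity, of which there are at most $q^r-1$.

The motive $K\{\tau\}$ of $\varphi$ is pure with $a/b=1/r$. In the basis $e_i=\tau^{i-1}$, the columns of $\Theta$ are
$$e_2,\ \dots,\ e_r,\ (t-\theta,-g_1,\dots,-g_{r-1})^{\mathsf T}.$$
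So $\Theta$ is polynomial of degree $1$, while $\Theta^{-1}$ has a simple pole at $\theta$ and is regular at $\infty$. The same holds for the matrix $\Theta'$ of $\varphi'$.

Thus $G=\Theta\otimes(\Theta'^{-1})^{\mathsf T}$ has size $(1,\ c(\ell+1)Dh_0)$, and $\deg_tG_i$ is bounded above by (1). Every nonzero polynomial solution of $U=\Theta U^\sigma\Theta'^{-1}$ gives an isogeny $\varphi\to\varphi'$ of degree $q^{\deg\det U}$. Theorem E with $n=r^2$ and $R=0$ gives
$$\ell\le(4r^3+\varepsilon/2)\log_q\big((\ell+1)Dh_0\big)+c.$$
Absorbing $\log_q(\ell+1)$ into the left side gives $\ell\le(4r^3+\varepsilon)\log_q(Dh_0)+c$. ∎

*Proof of Theorem D.* Let $M$ be the motive of $\mathbb E$. Its weights are positive (see [Tae]), that is,
$$\deg_t\Theta_i^{-1}\to-\infty.\tag{13}$$
For completeness, consider the Dieudonné–Manin decomposition of $M\otimes\bar K((1/t))$. Since $M$ is finitely generated over $K\{\tau\}$, its image in a summand of weight $\le0$ would be bounded. But that image is nonzero and stable under $t$, which is impossible.

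Evaluation at $x$ is a point $\chi$ of $M$ that kills $aM$. Define a column vector $w$ by
$$w_j=\sum_{i\ge0}\chi(t^ie_j)\,t^{-i-1}.$$
For $b\in\mathbb F_q[t]$, the vector $bw$ is polynomial exactly when $\chi(bM)=0$, that is, when $a\mid b$.

The equations $\chi(t^i\tau e_j)=\chi(t^ie_j)^q$ say that $y=\Theta^{\mathsf T}w-w^\sigma$ is polynomial. Its degree is less than $d$. By Lemma 6.1(b), $\lambda_v(w)\le\mu_v$, so $h(y)\le cH$. Hence
$$G=\begin{pmatrix}\Theta^{-\mathsf T}&\Theta^{-\mathsf T}y\\0&1\end{pmatrix}$$
has size $(2d,cH)$, and the operator $u\mapsto Gu^\sigma$ fixes $\binom w1$. Moreover
$$G_i=\begin{pmatrix}\Theta_i^{-\mathsf T}&w-\Theta_i^{-\mathsf T}w^{\sigma^i}\\0&1\end{pmatrix},$$
whose degree is bounded above by (13).

Let $\binom ub$ be a polynomial fixed vector. Then $b\in\mathbb F_q[t]$, and $u-bw=\Theta_i^{-\mathsf T}(u-bw)^{\sigma^i}$ for all $i$. By (13), $u=bw$. So the module of polynomial fixed vectors is generated by $a\binom w1$, which has degree $\deg a$. Theorem E gives
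$$\deg a\le9(r+1)d\log_qH+c.\qquad∎$$

## References

[An] G. W. Anderson, *t-motives*, Duke Math. J. 53 (1986).

[B] F. Breuer, *Torsion bounds for elliptic curves and Drinfeld modules*, J. Number Theory 130 (2010).

[BPR] F. Breuer, F. Pazuki, M. H. Razafinjatovo, *Heights and isogenies of Drinfeld modules*, Acta Arith. 197 (2021); arXiv:1908.03485.

[DD] S. David, L. Denis, *Isogénie minimale entre modules de Drinfeld*, Math. Ann. 315 (1999).

[HH] U. Hartl, S. Hüsken, *A criterion for good reduction of Drinfeld modules and Anderson motives in terms of local shtukas*, arXiv preprint (2013).

[Ma] B. H. Matzat, *Frobenius modules and Galois groups*, in: Galois Theory and Modular Forms, Kluwer, 2004.

[MW] D. Masser, G. Wüstholz, *Isogeny estimates for abelian varieties, and finiteness theorems*, Ann. of Math. 137 (1993).

[N] K. Nishioka, *Mahler Functions and Transcendence*, Lecture Notes in Math. 1631, Springer, 1996.

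[P] R. Pink, *The isogeny conjecture for A-motives*, Invent. Math. 173 (2008).

[S] N. Stalder, *The semisimplicity conjecture for A-motives*, Compositio Math. 146 (2010); arXiv:0809.0224.

[Tae] L. Taelman, *Artin t-motifs*, J. Number Theory 129 (2009).

[Tag] Y. Taguchi, *Finiteness of an isogeny class of Drinfeld modules*, J. Number Theory 74 (1999).
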